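\documentclass{article}
\usepackage[text={155mm,220mm},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Learning de Finetti's mixing measure is Gaussian deconvolution,\\ up to an exponentially small error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $m$ exchangeable sequences of length $N$, each drawn from a mixture of product distributions with an analytic probability kernel. We show that once $N$ exceeds a constant multiple of $\log m$, every statistical problem about de Finetti's mixing measure, finite or not, lies between two Gaussian location mixture problems whose noise levels are as close to each other as desired. The order $\log m$ cannot be reduced. The result follows from an exponentially accurate form of asymptotic normality: $N$ observations from one analytic model can be converted, without knowledge of the parameter, into $RN$ observations from another with variational error $e^{-cN}$, provided that the Fisher information of the first exceeds $R$ times that of the second. If the inequality is reversed in some direction at some point, the error does not vanish. For finite mixtures the comparison holds with relative error, so no restriction on $m$ is needed. As applications we obtain the minimax rate for smooth mixing densities for all regular analytic kernels, and nearly efficient normal inference in the incidental parameter problem with sequences of logarithmic length.
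\end{abstract}

\tableofcontents

\section{Introduction}

Grouped data are often modeled in two stages. Each group receives a latent parameter from a population distribution, and the members of the group are then drawn independently from a distribution indexed by that parameter. By de Finetti's theorem, every infinite exchangeable sequence has this form. Given a probability kernel $\{P_\theta\}_{\theta\in\Theta}$ with $\Theta\subset\R^q$ and a mixing measure $G$ on $\Theta$, a sequence of length $N$ follows the mixture of product distributions
\begin{equation}\label{eq:model}
P_{G,N}=\int P_\theta^{\otimes N}\,G(d\theta).
\end{equation}
One observes $m$ independent sequences from $P_{G,N}$ and wishes to learn about $G$. The question studied here, raised by Wei and Nguyen \cite{WN}, is how the two sample sizes $m$ and $N$ determine what can be learned.

Wei and Nguyen treat a fixed mixing measure $G_0$ with a known finite number of atoms. They prove \emph{inverse bounds}, which control the distance from $G$ to $G_0$ by the variational distance between $P_{G,N}$ and $P_{G_0,N}$, in a neighborhood that depends on $G_0$ and $N$. For bounded sequence lengths they deduce posterior contraction at the rate $m^{-1/2}$ for the weights and $(mN)^{-1/2}$ for the atoms, up to logarithms; see also the survey \cite{NW}. For mixing measures that are not finite, sharp results in both $m$ and $N$ have been obtained mainly for the Bernoulli kernel, where the model has a polynomial structure \cite{TKV,VKVK,LK}.

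There is one kernel for which the role of $N$ is transparent. If $P_\theta$ is Gaussian with mean $\theta$, the sequence average is sufficient, and \eqref{eq:model} amounts to $G$ convolved with noise of variance $1/N$. That model has a rich theory \cite{Fan,HK,WY,DWYZ}. One would like to reduce every regular kernel to it by the central limit theorem. The obstacle is accuracy. The normal approximation to one sequence has an error that is polynomial in $1/N$, and the errors accumulate over the $m$ sequences. So the approximation is of no use when there are many short sequences, which is the case where sharing information across groups matters most.

We show that this obstacle disappears if one gives up an arbitrarily small fraction of the information. Let $\{P_\theta\}$ and $\{Q_\theta\}$ be analytic kernels with Fisher information matrices $I_P$ and $I_Q$, and let $\theta\mapsto P_\theta$ be injective on the compact set $\Theta$. Theorem~\ref{thm:main} states that if $I_P-R\,I_Q$ is positive definite on $\Theta$, then there are Markov kernels $K_N$, not depending on $\theta$, such that
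\begin{equation}\label{eq:main}
\sup_{\theta\in\Theta}V\Bigl(K_NP_\theta^{\otimes N},\,Q_\theta^{\otimes\lfloor RN\rfloor}\Bigr)\le Ce^{-cN}.
\end{equation}
Here $V$ is the variational distance. Either kernel may be Gaussian, and either may be discrete. The consequences for \eqref{eq:model} are the following.

\begin{itemize}
\item The mixture $P_{G,N}$ can be converted into a Gaussian location mixture with noise variance of order $1/N$, and can be generated from one, with error $Ce^{-cN}$. One pair of conversions serves for all mixing measures $G$, and the ratio of the two noise variances can be arbitrarily close to one (Theorem~\ref{thm:mix}). Hence for $N\ge C\log m$, upper and lower bounds for every class of mixing measures and every bounded loss carry over from the Gaussian model (Corollary~\ref{cor:transfer}).

\item For mixing measures with at most $k$ atoms, the exponentially small error is relative and not absolute (Theorem~\ref{thm:finite}). This gives two-sided inverse bounds with no separation condition and no restriction on $m$.

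\item A mixing density of smoothness $s$ can be estimated at a point at the exact rate
\[
m^{-s/(2s+q)}+\bigl\{N\log(e+mN^{-s-q/2})\bigr\}^{-s/2}
\]
whenever $N\ge C\log m$ (Theorem~\ref{thm:smooth}). In the same range, a parameter shared by all sequences has a nearly efficient estimator with a normal pivot (Corollary~\ref{cor:NS}).

\item The condition on the Fisher information, the small loss of information, the exponential order of the error and the threshold $\log m$ are all necessary in general, and so is a form of analyticity (Proposition~\ref{prop:sharp}).
\end{itemize}

Section~\ref{sec:background} reviews related work and outlines the proof, and Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:conversion} states the conversion theorem. Sections~\ref{sec:inverse} and \ref{sec:estimation} apply it to inverse bounds and to estimation. Section~\ref{sec:sharp} concerns sharpness, and Section~\ref{sec:discussion} discusses limitations. The longer proofs are in the Appendix.

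\paragraph{Notation}
We write $P_{\theta,N}=P_\theta^{\otimes N}$ and $V(P,Q)=\sup_E|P(E)-Q(E)|$. The maximum norm on $\mathbb{C}^q$ is $|\cdot|$, and $\D(\theta_0,r)=\{\theta\in\mathbb{C}^q:|\theta-\theta_0|<r\}$. For symmetric matrices, $A\succ B$ means that $A-B$ is positive definite. All sample spaces are standard Borel. The constants $C,c>0$ may change from line to line. They may depend on the kernels, on $\Theta$ and on other fixed quantities, but never on $m$, $N$, $\theta$ or $G$.

\section{Background and overview}\label{sec:background}

\subsection{Comparison of product distributions}

Le Cam's deficiency of $N$ observations from $P$ with respect to $N'$ observations from $Q$ is
\[
\delta_\Theta(P,N;Q,N')=\inf_K\,\sup_{\theta\in\Theta}V(KP_{\theta,N},Q_{\theta,N'}),
\]
where $K$ ranges over Markov kernels. The theory of local asymptotic normality shows that the Fisher information decides whether such deficiencies tend to zero \cite{LeCam}. Quantitative versions give errors that are polynomial in $1/N$; see \cite{Carter} for multinomial models and \cite{Mammen} for the effect of additional observations. The new point in \eqref{eq:main} is the exponential accuracy.

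Highly accurate conversions are known in some other settings. For a parameter set with two points, exact conversion in large samples is governed by R\'enyi divergences \cite{MPST}. For certain location models with a single observation, accurate reductions have been built from signed kernels and rejection sampling \cite{LBP}. The closest source of ideas for us is the Bernoulli factory problem \cite{KO}, which asks how to toss a coin of bias $f(p)$ using a coin of unknown bias $p$. Nacu and Peres \cite{NP} showed that analyticity of $f$ is what allows the number of tosses to have exponential tails. Their construction uses an unspecified constant number of inputs per output. To our knowledge, exponential accuracy at the rate given by the Fisher information has not been obtained before.

\subsection{General approach and techniques}

A small part of the sample locates $\theta$ in a fixed small neighborhood, with exponentially small failure probability. Within that neighborhood we produce the output in blocks of a fixed large length $n$. Each block has \emph{exactly} the required distribution, but the number of input observations that it consumes is random. If this number has the right mean and exponential tails, a Chernoff bound shows that the input suffices with probability $1-e^{-cN}$. The error in the distribution is thus traded for a large deviation of the running time.

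To produce one block, we first apply the usual conversion given by asymptotic normality. Its output is approximately correct. We discard the output with a small probability, chosen so that the law of what is kept lies below the target. What is missing is then a positive measure of small mass. After a discard we sample exactly from this remainder, using a Bernoulli factory.

The essential estimate is that sampling from the remainder costs only $O(n)$ observations on average. Since this is needed only rarely, its share of the total cost is negligible. Two facts give the estimate. First, the normal approximation holds for \emph{complex} local parameters, so the log-density of the remainder is holomorphic, and typically of order one, on a polydisc of radius $n^{-1/2}$. Second, a random walk amplifies the bias of a coin by a factor $\sqrt n$ in about $n$ steps.

\section{Preliminaries}\label{sec:prelim}

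\subsection{Analytic kernels}

Throughout, $\Omega\subset\R^q$ is open and $\Theta\subset\Omega$ is compact. The following condition is of the type introduced by Skovgaard \cite{Skovgaard}.

\begin{definition}\label{def:analytic}
A kernel $\{P_\theta\}_{\theta\in\Omega}$ on $\mathfrak X$ is \emph{analytic} if for each $\theta_0\in\Omega$ there are $r>0$ and a measurable function $\ell_\theta(x)$, holomorphic in $\theta\in\D(\theta_0,r)$ with $\ell_{\theta_0}=0$, such that:
\begin{enumerate}[label=(A\arabic*)]
\item for real $\theta$, the function $\ell_\theta$ is real and $dP_\theta=e^{\ell_\theta}dP_{\theta_0}$;
\item the envelope $M(x)=\sup_\theta|\ell_\theta(x)|$ satisfies $\E_{\theta_0}e^{\tau M}<\infty$ for some $\tau>0$.
\end{enumerate}
It is \emph{regular on} $\Theta$ if, in addition, $\theta\mapsto P_\theta$ is injective on $\Theta$ and the Fisher information $I_P(\theta)$ is positive definite on $\Theta$.
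\end{definition}

The Schwarz lemma gives $|\ell_\theta|\le M|\theta-\theta_0|/r$, so one may differentiate under the integral near $\theta_0$. It follows that $\theta\mapsto P_\theta$ is smooth in the variation norm, that $I_P$ is real analytic, and that $\chi^2(P_\theta,P_{\theta_0})\to0$ as $\theta\to\theta_0$. The gradient $\dot\ell$ and the Hessian $\ddot\ell$ at $\theta_0$ satisfy $\E_{\theta_0}\dot\ell=0$ and $\E_{\theta_0}\dot\ell\dot\ell^\top=-\E_{\theta_0}\ddot\ell=I_P(\theta_0)$.

\begin{exa}
An exponential family with sufficient statistic $S$ is analytic if its natural parameter is a real analytic function of $\theta$ with values in the interior of the natural parameter space. Indeed, $M\le C(1+|S|)$. This covers the Bernoulli, Poisson, gamma and Gaussian kernels, and curved families. Student location-scale families are analytic with $M$ bounded.

The hierarchical example of \cite{WN}, in which $P_\theta$ is itself a Gaussian location mixture with positive weights and distinct means, is also analytic. For large $|x|$ the component with the extreme mean dominates the density, uniformly over complex $\theta$ near $\theta_0$, and for bounded $x$ the density ratio is close to one. Hence $M\le C(1+|x|)$.
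\end{exa}

\begin{lem}[Preliminary estimator]\label{lem:pilot}
Let $P$ be analytic and injective on $\Theta$, and let $\rho>0$. There is an estimator $\tilde\theta\in\Theta$ based on $N$ observations such that $\sup_{\theta\in\Theta}\Pb_\theta(|\tilde\theta-\theta|\ge\rho)\le Ce^{-cN}$.
\end{lem}

\begin{proof}
By compactness there are finitely many events $E_j$ and a number $\gamma>0$ such that $\max_j|P_\theta(E_j)-P_{\theta'}(E_j)|\ge\gamma$ whenever $\theta,\theta'\in\Theta$ and $|\theta-\theta'|\ge\rho$. Let $\tilde\theta$ minimize the largest discrepancy between the probabilities of the $E_j$ and their empirical frequencies. Then $|\tilde\theta-\theta|<\rho$ when all frequencies are within $\gamma/3$ of their means. Hoeffding's inequality completes the proof.
\end{proof}

\subsection{Exact simulation}

Fix an analytic kernel $P$ and a point $\theta_0\in\Omega$. A \emph{procedure} reads independent observations from $P_\theta$ one at a time, may use independent randomness, and stops with an output after reading $T$ observations. It may depend on $\theta_0$ but not on $\theta$.

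\begin{definition}
A procedure is \emph{light-tailed} if $\E_{\theta_0}e^{\lambda T}<\infty$ for some $\lambda>0$. Its \emph{cost} is $\E_{\theta_0}T$. It \emph{simulates} a family of distributions $\{S_\theta\}$ if it is light-tailed and its output has law exactly $S_\theta$ for all real $\theta$ in some neighborhood of $\theta_0$.
\end{definition}

We shall use the following \emph{composition rule}. Suppose that a procedure makes $J$ calls to subroutines from a finite list, each run on unread observations. Suppose also that $J$ has an exponential moment under $\theta_0$, and that each subroutine is light-tailed with cost at most $b$. Then the procedure is light-tailed with cost at most $b\,\E_{\theta_0}J$. The cost bound follows by conditioning on the past before each call. The same conditioning gives
\[
\Pb_{\theta_0}(T>t)\le\Pb_{\theta_0}(J>\epsilon t)+C^{\epsilon t}e^{-\lambda t}
\]
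for some $\lambda>0$ and $C\ge1$, and the right side decays exponentially when $\epsilon$ is small.

The next lemma explains why it is enough to control the running time at the single point $\theta_0$.

\begin{lem}\label{lem:nbhd}
If a procedure is light-tailed with cost less than $b$, then there are $\lambda>0$, $\varrho<1$ and a neighborhood $U$ of $\theta_0$ such that $\E_\theta e^{\lambda(T-b)}\le\varrho$ for all $\theta\in U$.
\end{lem}

\begin{proof}
The event $\{T>t\}$ depends only on the first $t$ observations and the auxiliary randomness. By the Cauchy--Schwarz inequality,
\[
\Pb_\theta(T>t)\le\{1+\chi^2(P_\theta,P_{\theta_0})\}^{t/2}\,\Pb_{\theta_0}(T>t)^{1/2}\le Ce^{-ct}
\]
for $\theta$ near $\theta_0$. Each $\Pb_\theta(T>t)$ is continuous in $\theta$, so $\E_\theta e^{\lambda T}$ is continuous at $\theta_0$ for small $\lambda$. Since $\E_{\theta_0}T<b$, we have $\E_{\theta_0}e^{\lambda(T-b)}<1$ for small $\lambda>0$.
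\end{proof}

\section{Conversion of product distributions}\label{sec:conversion}

This section contains the main theorem. The two kernels may have different sample spaces.

\begin{thm}\label{thm:main}
Let $P$ and $Q$ be analytic kernels on $\Omega$, with $P$ injective on $\Theta$, and let $R>0$. If $I_P(\theta)\succ R\,I_Q(\theta)$ for every $\theta\in\Theta$, then for all $N\ge1$,
\[
\delta_\Theta(P,N;Q,\lfloor RN\rfloor)\le Ce^{-cN}.
\]
\end{thm}

The theorem rests on a local statement that involves no error at all. It is proved in Appendix~\ref{app:local}.

\begin{prop}[Exact simulation at the Fisher rate]\label{prop:local}
Let $P$ and $Q$ be analytic kernels, and suppose that $\kappa I_P(\theta_0)\succ I_Q(\theta_0)$ for some $\kappa>0$. Then for some $n\ge1$ the family $\{Q_{\theta,n}\}$ can be simulated from observations of $P_\theta$ at cost less than $\kappa n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
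By compactness there is $\kappa<1/R$ with $\kappa I_P\succ I_Q$ on $\Theta$. For each $\theta_0\in\Theta$, Proposition~\ref{prop:local} and Lemma~\ref{lem:nbhd} give an open neighborhood $U$, a block length $n$ and a procedure with the following properties. For every $\theta\in U$, the output has law $Q_{\theta,n}$ and $\E_\theta e^{\lambda(T-\kappa n)}\le\varrho<1$. Cover $\Theta$ by finitely many such neighborhoods. Choose $\rho>0$ so that every ball of radius $\rho$ centered in $\Theta$ lies in one of them.

Use $\lfloor(1-\kappa R)N/2\rfloor$ observations to compute the estimator $\tilde\theta$ of Lemma~\ref{lem:pilot}. Select a neighborhood $U$ that contains the ball of radius $\rho$ about $\tilde\theta$. Run its procedure $j=\lceil RN/n\rceil$ times on the remaining observations, and return the first $\lfloor RN\rfloor$ output coordinates. If the observations run out, return a fixed point. This defines a Markov kernel $K_N$.

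Except with probability $Ce^{-cN}$, we have $\theta\in U$. Condition on such a value of $\tilde\theta$, and imagine that the supply of observations is unlimited. The runs are then independent and their joint output is exact. By Markov's inequality they read more than $\kappa nj$ observations with probability at most $\varrho^{\,j}$. For large $N$, at least
\[
(1+\kappa R)N/2\ge\kappa RN+\kappa n\ge\kappa nj
\]
observations are available. Since there are finitely many neighborhoods, the total error is at most $Ce^{-cN}$. Small $N$ is covered by enlarging $C$.
\end{proof}

A first consequence is a nearly efficient estimator whose distribution is normal to exponential accuracy.

\begin{cor}\label{cor:normal}
Let $P$ be regular on $\Theta$ and let $\epsilon>0$. There is a randomized statistic $(\hat\theta,\hat\Sigma)$ of $N$ observations with the following property. For every $\theta\in\Theta$, its law is within variational distance $Ce^{-cN}$ of a law under which
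\[
\hat\Sigma\prec(1+\epsilon)I_P(\theta)^{-1}\qquad\text{and}\qquad\hat\theta\mid\hat\Sigma\sim\Nc(\theta,\hat\Sigma/N).
\]
\end{cor}

\begin{proof}
Put $R=1+\epsilon/2$. Choose finitely many compact sets $\Theta_j\subset\Theta$ whose relative interiors cover $\Theta$, and matrices $\Sigma_j$ with $RI_P^{-1}\prec\Sigma_j\prec(1+\epsilon)I_P^{-1}$ on $\Theta_j$. By Lemma~\ref{lem:pilot}, $N-\lceil N/R\rceil$ observations select an index $j$ such that $\theta\in\Theta_j$, except with probability $Ce^{-cN}$. Apply Theorem~\ref{thm:main} on $\Theta_j$ to the other observations, with $Q_\theta=\Nc(\theta,\Sigma_j)$. Let $\hat\theta$ be the average of $N$ outputs, and let $\hat\Sigma=\Sigma_j$.
\end{proof}

\section{Inverse bounds for mixtures of product distributions}\label{sec:inverse}

From now on $P$ is regular on $\Theta$. Let $\psi:\Omega\to\R^D$ be real analytic and injective on $\Theta$, with Jacobian matrix $J_\psi$. Let $0<a<b$ satisfy
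\begin{equation}\label{eq:ab}
a\,J_\psi^\top J_\psi\prec I_P\prec b\,J_\psi^\top J_\psi\qquad\text{on }\Theta.
\end{equation}
For $t>0$, define the Gaussian location mixture
\[
\Gamma_{G,t}=\int\Nc\bigl(\psi(\theta),t^{-1}\Id\bigr)\,G(d\theta).
\]

\begin{rem}[Choices of $\psi$]\label{rem:psi}
The choice $\psi(\theta)=\theta$ is always possible, with $a$ and $b$ bracketing the eigenvalues of $I_P$. Then $\Gamma_{G,t}$ is the ordinary deconvolution model.

One can also make both $a$ and $b$ arbitrarily close to one. If $\Omega$ is an interval on which $I_P>0$, take the variance-stabilizing map $\psi=\int\sqrt{I_P}$. In general, Nash's theorem \cite{Nash} gives a smooth map into a Euclidean space with $J_\psi^\top J_\psi=I_P$ on a neighborhood of $\Theta$. Approximate this map and its first derivatives on $\Theta$ by a polynomial map, and append a small multiple of $\theta$ to ensure injectivity.
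\end{rem}

\subsection{General mixing measures}

\begin{thm}\label{thm:mix}
Under \eqref{eq:ab} there are Markov kernels $K_N$ and $K_N'$ such that for every probability measure $G$ on $\Theta$,
\[
V(K_NP_{G,N},\Gamma_{G,aN})\le Ce^{-cN},\qquad V(K_N'\Gamma_{G,bN},P_{G,N})\le Ce^{-cN}.
\]
In particular, for all probability measures $G,G'$ on $\Theta$,
\[
V(\Gamma_{G,aN},\Gamma_{G',aN})-Ce^{-cN}\le V(P_{G,N},P_{G',N})\le V(\Gamma_{G,bN},\Gamma_{G',bN})+Ce^{-cN}.
\]
\end{thm}

\begin{proof}
The kernel $\Nc(\sqrt t\,\psi(\theta),\Id)$ is analytic and injective on $\Theta$, with Fisher information $tJ_\psi^\top J_\psi$. By sufficiency, its $N$-fold product can be converted exactly to and from one observation of $\Nc(\psi(\theta),(tN)^{-1}\Id)$. Apply Theorem~\ref{thm:main} with $R=1$, once with $t=a$ as the target and once with $t=b$ as the source. This proves the first display when $G$ is a point mass, and integrating over $G$ gives the general case. The second display follows because Markov kernels do not increase $V$.
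\end{proof}

\subsection{Finite mixing measures}

When the number of atoms is bounded, the error in the comparison is proportional to the quantities being compared. The proof is in Appendix~\ref{app:finite}.

\begin{thm}\label{thm:finite}
Assume \eqref{eq:ab} and fix $k\ge1$. There are $C$, $c$ and $N_0$ such that for all $N\ge N_0$ and all $G,G'$ with at most $k$ atoms in $\Theta$,
\[
(1-Ce^{-cN})\,V(\Gamma_{G,aN},\Gamma_{G',aN})\le V(P_{G,N},P_{G',N})\le(1+Ce^{-cN})\,V(\Gamma_{G,bN},\Gamma_{G',bN}).
\]
\end{thm}

Atoms may collide and weights may vanish. So for $N\ge N_0$, any inverse bound in variational distance for finite Gaussian location mixtures, such as those in \cite{HK,WMN}, yields one for every regular analytic kernel. In particular, taking $\psi(\theta)=\theta$, the inverse bounds of \cite{WN} for such kernels follow from their Gaussian case. No transform of the data has to be found, and no oscillatory integral has to be estimated.

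\section{Estimation of de Finetti mixing measures}\label{sec:estimation}

Fix a class of mixing measures on $\Theta$ and a loss function with values in $[0,1]$. Let $\mathcal R_P(m,N)$ be the minimax risk, over randomized rules, given $m$ independent sequences from $P_{G,N}$. Let $\mathcal R_\Gamma(m,t)$ be the same risk given $m$ independent observations from $\Gamma_{G,t}$.

\begin{cor}[Transfer of minimax risks]\label{cor:transfer}
Under \eqref{eq:ab}, for every class and every loss,
\[
\mathcal R_\Gamma(m,bN)-Cme^{-cN}\le\mathcal R_P(m,N)\le\mathcal R_\Gamma(m,aN)+Cme^{-cN}.
\]
The constants do not depend on the class or the loss.
\end{cor}

\begin{proof}
Apply $K_N$ to each sequence, or $K_N'$ to each Gaussian observation. The variational errors add over the $m$ coordinates.
\end{proof}

The conversions act on one sequence at a time and are accurate conditionally on its latent parameter. The same argument therefore covers unequal lengths $N_1,\dots,N_m$, with error $C\sum_ie^{-cN_i}$. It also covers losses that depend on the latent parameters, as in empirical Bayes problems. We give two applications.

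\subsection{Smooth mixing densities}

Let $\theta_*$ be an interior point of $\Theta$, and let $s>0$. Let $\mathcal G$ be the class of probability densities on $\R^q$ that are supported in $\Theta$ and have H\"older norm of order $s$ at most $L$. We take $L$ large enough that $\mathcal G$ contains a density $g_0$ with $g_0(\theta_*)>0$ and norm at most $L/2$.

\begin{thm}\label{thm:smooth}
Let $P$ be regular on $\Theta$. There is a constant $C_*$ such that for all large $m$ and all $N\ge C_*\log m$,
\[
\inf_{\hat g}\sup_{g\in\mathcal G}\E\,|\hat g-g(\theta_*)|\asymp m^{-s/(2s+q)}+\bigl\{N\log(e+mN^{-s-q/2})\bigr\}^{-s/2},
\]
where $\hat g$ is based on $m$ sequences of length $N$ with mixing density $g$.
\end{thm}

The proof, in Appendix~\ref{app:smooth}, is a computation in the Gaussian model. The critical length is $N\asymp m^{2/(2s+q)}$. Beyond it, the latent parameters are as good as observed. Below it, additional sequences help only logarithmically. The theorem should be compared with the recent work of Lee and Kennedy \cite{LK}, who determine pointwise rates for the binomial kernel. They also treat very short sequences, which we do not.

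\subsection{Incidental parameters}

Suppose that sequence $i$ has parameter $\theta_i=(\beta,\lambda_i)\in\Theta$, where $\beta$ is shared and the $\lambda_i$ are arbitrary. This is the problem of Neyman and Scott \cite{NS}. Corrections of any fixed order for the bias of maximum likelihood are available \cite{HN,DJ,BJW}, in settings more general than ours. They give valid inference when $N$ grows like a power of $m$. For analytic kernels, logarithmic growth suffices.

Let $\tilde I(\theta)$ be the inverse of the $\beta$-block of $I_P(\theta)^{-1}$. The Cram\'er--Rao bound for $\beta$ is then $\{N\sum_i\tilde I(\theta_i)\}^{-1}$.

\begin{cor}\label{cor:NS}
Let $P$ be regular on $\Theta$ and let $\epsilon>0$. There is a randomized statistic $(\hat\beta,W)$ such that, uniformly in $\beta,\lambda_1,\dots,\lambda_m$,
\[
V\Bigl(\mathrm{Law}\bigl\{(NW)^{1/2}(\hat\beta-\beta)\bigr\},\,\Nc(0,\Id)\Bigr)\le Cme^{-cN},
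\]
and $W\succ(1+\epsilon)^{-1}\sum_i\tilde I(\theta_i)$ with probability at least $1-Cme^{-cN}$.
\end{cor}

\begin{proof}
Apply Corollary~\ref{cor:normal} to each sequence. Let $\hat\beta_i$ be the $\beta$-part of $\hat\theta_i$, and let $W_i$ be the inverse of the $\beta$-block of $\hat\Sigma_i$. Put $W=\sum_iW_i$ and $\hat\beta=W^{-1}\sum_iW_i\hat\beta_i$. Under the product of the approximating laws, $W_i\succ(1+\epsilon)^{-1}\tilde I(\theta_i)$, and given the $\hat\Sigma_i$ we have $\hat\beta\sim\Nc(\beta,(NW)^{-1})$.
\end{proof}

\section{Sharpness of bounds}\label{sec:sharp}

The next proposition is proved in Appendix~\ref{app:sharp}.

\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}[label=\alph*)]
\item Let $P$ and $Q$ be analytic. Suppose that $h^\top I_P(\theta_0)h<R\,h^\top I_Q(\theta_0)h$ for some $h\in\R^q$ and some interior point $\theta_0$ of $\Theta$. Then $\liminf_N\delta_\Theta(P,N;Q,\lfloor RN\rfloor)>0$.

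\item Let $\Theta=[1,3]$, let $P_\theta$ be Poisson with mean $\theta^2/4$, and let $Q_\theta=\Nc(\theta,1)$, so that $I_P=I_Q=1$. For large $N$, both $\delta_\Theta(P,N;Q,N)$ and $\delta_\Theta(Q,N;P,N)$ are at least $cN^{-3/2}$.

\item Let $P$ be the Bernoulli kernel on $\Theta=[1/4,3/4]$, let $\psi(\theta)=\theta$, and let $a>0$. For every $N$ there are $G,G'$ such that
\[
P_{G,N}=P_{G',N}\qquad\text{and}\qquad V(\Gamma_{G,aN},\Gamma_{G',aN})\ge e^{-8\pi^2N/a}.
\]

\item Let $P$ and $\Theta$ be as in c), and let $Q$ be any kernel with $\delta_\Theta(P,N;Q,\lfloor RN\rfloor)\le Ce^{-cN}$ for all $N$. Then $\theta\mapsto Q_\theta(E)$ is real analytic on $\Theta$ for every event $E$.
\end{enumerate}
\end{prop}

Part a) and Theorem~\ref{thm:main} identify the Fisher information as the exact exchange rate between analytic kernels. Part b) shows that at the critical rate the error can be polynomial, so some information must be given up.

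Part c) shows that the error in Theorem~\ref{thm:mix} cannot decay faster than exponentially. It also shows that the order $\log m$ is needed in Corollary~\ref{cor:transfer}. If $m\ge e^{20\pi^2N/a}$ and $N\to\infty$, then $m$ Gaussian observations distinguish $G$ from $G'$ with vanishing error, while the Bernoulli sequences cannot distinguish them at all.

\section{Extensions and discussions}\label{sec:discussion}

\subsection{On the assumptions}

Our kernels have a common support and a nonsingular Fisher information. This excludes the uniform and Dirichlet process kernels treated in \cite{WN}, and kernels that are themselves overfitted mixtures. For kernels with finitely many derivatives, one expects a polynomial error whose order grows with the smoothness. We have not proved this.

\subsection{Constants and computation}

The exponent $c$ in Theorem~\ref{thm:main} is not explicit. It would be interesting to determine how the best exponent behaves as $R$ approaches its critical value, since that would give the best constant in the condition $N\ge C\log m$. The conversions are randomized and are not designed for computation. They show what the data can achieve, and they give lower bounds that apply to all methods.

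\appendix

\section{Proof of Proposition~\ref{prop:local}}\label{app:local}

Throughout this appendix $\theta_0$ is fixed, and $I_P,I_Q$ are evaluated at $\theta_0$. The hypothesis implies $I_P\succ0$. We use one result from the literature on exact simulation.

\begin{thm}[Nacu and Peres \cite{NP}]\label{thm:NP}
Let $S\subset(0,1)$ be a closed interval, and let $f:S\to(0,1)$ be real analytic. There is an algorithm which, for every $p\in S$, turns independent tosses of a coin with success probability $p$ into one toss with success probability $f(p)$. The number of tosses that it uses has exponential tails.
\end{thm}

\subsection{Random signs with amplified means}

\begin{lem}\label{lem:signs}
There is a constant $C_0$ such that the following holds for every $n\ge1$. There are holomorphic coordinates $z=z(\theta)$ near $\theta_0$, real for real $\theta$ and with $z(\theta_0)=0$, such that:
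\begin{enumerate}[label=\alph*)]
\item the inverse map $z\mapsto\theta$ is holomorphic on $\D(0,4q)$ and maps it into $\D(\theta_0,n^{-1/2})$;
\item for each $i\le q$, a random sign in $\{-1,1\}$ with mean $z_i(\theta)$ can be simulated at cost at most $C_0n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be the truncated score $\dot\ell\,\one\{|\dot\ell|\le t\}$, centered under $P_{\theta_0}$ and scaled so that $|Z|\le1$. The map $u(\theta)=\int Ze^{\ell_\theta}dP_{\theta_0}$ is holomorphic near $\theta_0$ and vanishes there. Its Jacobian at $\theta_0$ is a positive multiple of $\E_{\theta_0}[\dot\ell\dot\ell^\top\one\{|\dot\ell|\le t\}]$, which is nonsingular if $t$ is large. Put $v_i=\operatorname{artanh}u_i$. By the inverse function theorem, $v$ has a holomorphic inverse on some $\D(0,r_1)$, with $|v^{-1}(w)-\theta_0|\le C_1|w|$. Define
\[
B=4q\max\{C_1,1/r_1\},\qquad A=\lceil\sqrt n\,\rceil,\qquad z=BAv.
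\]
Then a) holds, and $B$ does not depend on $n$.

From one observation $X$, draw a sign with conditional mean $Z_i(X)$. Its mean is $u_i(\theta)$. Run a random walk from zero with independent steps of this kind until it reaches $\pm A$. By the gambler's ruin formula, the sign of the endpoint has mean $\tanh(Av_i(\theta))$. At $\theta_0$ the walk is symmetric, so this subroutine is light-tailed with cost $A^2\le4n$.

Now apply Theorem~\ref{thm:NP} to
\[
f(p)=\tfrac12\{1+B\operatorname{artanh}(2p-1)\}
\]
on the closed interval where $f\in[1/4,3/4]$. This turns signs with mean $\tanh(Av_i)$ into a sign with mean $BAv_i=z_i$, whenever $|z_i|\le1/2$. The function $f$ does not depend on $n$, and at $\theta_0$ we have $p=1/2$. So under $\theta_0$ the number of walks has exponential tails and a mean that does not depend on $n$. The composition rule gives b).
\end{proof}

\subsection{A rejection sampler}

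The acceptance step below uses Poisson thinning, a standard device in exact simulation \cite{BPR}.

\begin{lem}\label{lem:rejection}
Let $\nu$ be a nonzero finite measure on a space $\mathfrak Z$. Let $L_\theta(y)$ be measurable, holomorphic in $\theta\in\D(\theta_0,n^{-1/2})$ and real for real $\theta$. Suppose that
\[
L_{\theta_0}=0,\qquad|L_\theta(y)|\le\bar L(y),\qquad\int e^{3\bar L}d\nu<\infty.
\]
Then the probability measures proportional to $e^{L_\theta}\nu$ can be simulated at cost at most
\[
\frac{C_0n}{\nu(\mathfrak Z)}\int e^{2\bar L}\,d\nu.
\]
\end{lem}

\begin{proof}
Expand $L_\theta(y)=\sum_{\alpha\ne0}c_\alpha(y)z^\alpha$ in the coordinates of Lemma~\ref{lem:signs}. Here $\alpha$ is a multi-index of degree $\|\alpha\|=\sum_i\alpha_i$. The coefficients are real, and Cauchy's estimates give $|c_\alpha|\le\bar L\,(4q)^{-\|\alpha\|}$. Hence
\begin{equation}\label{eq:coef}
\sum_{\alpha\ne0}|c_\alpha|\,2^{\|\alpha\|}\le\bar L\Bigl\{\Bigl(1-\frac1{2q}\Bigr)^{-q}-1\Bigr\}\le\bar L.
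\end{equation}
Put $w=\sum_{\alpha\neq0}|c_\alpha|\le\bar L$ and $W=\int e^wd\nu$.

One trial proceeds as follows. Draw $y$ from $e^w\nu/W$, which requires no observations. For each $\alpha$, perform an independent Poisson number of tests with mean $2|c_\alpha(y)|$. A test multiplies $\|\alpha\|$ independent signs from Lemma~\ref{lem:signs}, of which $\alpha_i$ have mean $z_i$. It passes if the product has the same sign as $c_\alpha(y)$. Accept $y$ if all tests pass.

A test of type $\alpha$ fails with probability $\{1-\operatorname{sign}(c_\alpha)z^\alpha\}/2$. So given $y$, the acceptance probability is
\[
\prod_{\alpha\ne0}\exp\bigl(c_\alpha z^\alpha-|c_\alpha|\bigr)=e^{L_\theta(y)-w(y)}.
\]
Repeat the trials until one is accepted. For $\theta$ near $\theta_0$, the output has law proportional to $e^{L_\theta}\nu$.

Let $J_1$ be the number of signs used in one trial. By \eqref{eq:coef} and the inequality $2j\le2^j$,
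\[
\E[J_1\mid y]=2\sum_\alpha\|\alpha\|\,|c_\alpha|\le\bar L,\qquad
\E[2^{J_1}\mid y]=\exp\Bigl\{2\sum_\alpha|c_\alpha|(2^{\|\alpha\|}-1)\Bigr\}\le e^{2\bar L}.
\]
Thus $\E J_1\le W^{-1}\int e^{2\bar L}d\nu$ and $\E2^{J_1}\le W^{-1}\int e^{3\bar L}d\nu<\infty$. Under $\theta_0$ the number of trials is geometric with mean $W/\nu(\mathfrak Z)$. Apply the composition rule with signs in place of observations. It shows that the total number of signs has an exponential moment, and mean at most $\int e^{2\bar L}d\nu/\nu(\mathfrak Z)$. A second application of the rule, with Lemma~\ref{lem:signs}, completes the proof.
\end{proof}

\subsection{Normal approximation with complex local parameters}

Choose $0<\kappa'<\kappa$ with $\kappa'I_P\succ I_Q$, and put $n'=\lfloor\kappa'n\rfloor$. Let $X\sim P_{\theta_0,n'}$ and $Y\sim Q_{\theta_0,n}$. For large $n$ and $h\in\D(0,1)$, define
\[
\Lambda^P_h(X)=\sum_{i\le n'}\ell^P_{\theta_0+h/\sqrt n}(X_i),\qquad
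\Lambda^Q_h(Y)=\sum_{i\le n}\ell^Q_{\theta_0+h/\sqrt n}(Y_i).
\]
Suprema over $h$ are taken over $\D(0,1)$. The coupling in the next lemma is the usual one from Le Cam's theory. What we need is its validity for complex $h$.

\begin{lem}\label{lem:coupling}
For every $t>0$,
\begin{equation}\label{eq:expmom}
\limsup_{n\to\infty}\E\exp\Bigl(t\sup_h|\Lambda^Q_h(Y)|\Bigr)<\infty,
\end{equation}
and the same holds for $\Lambda^P$. Moreover, there are couplings of $X$ and $Y$ under which the function $k_h(Y)=\E[e^{\Lambda^P_h(X)}\mid Y]$ is almost surely holomorphic in $h$, and
\begin{equation}\label{eq:close}
\E\sup_h\bigl|k_h(Y)-e^{\Lambda^Q_h(Y)}\bigr|\to0\qquad\text{as }n\to\infty.
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta^P=n^{-1/2}\sum_i\dot\ell^P(X_i)$ and $\Delta^Q=n^{-1/2}\sum_i\dot\ell^Q(Y_i)$. By Cauchy's estimates, the derivatives of $\ell^Q$ up to order three are bounded by a multiple of its envelope $M$ on a fixed polydisc. Taylor's formula gives
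\[
\sup_h|\Lambda^Q_h|\le\sum_{j\le q}|\Delta^Q_j|+\frac Cn\sum_{i\le n}M(Y_i).
\]
The scores are centered, and they and $M$ have exponential moments. Hence, at any fixed argument, the moment generating functions of $\Delta^Q_j$ and of $n^{-1}\sum_iM(Y_i)$ are of the form $\{1+O(1/n)\}^n$. H\"older's inequality now gives \eqref{eq:expmom}. The argument for $\Lambda^P$ is the same.

Taylor's formula to third order and the law of large numbers give
\[
\sup_h\bigl|\Lambda^P_h-h^\top\Delta^P+\tfrac{\kappa'}2h^\top I_Ph\bigr|\to0,\qquad
\sup_h\bigl|\Lambda^Q_h-h^\top\Delta^Q+\tfrac12h^\top I_Qh\bigr|\to0
\]
in probability. Let $\Sigma=\kappa'I_P-I_Q$, and let $\xi\sim\Nc(0,\Sigma)$ be independent of $Y$. Both $\Delta^P$ and $\Delta^Q+\xi$ converge in distribution to $\Nc(0,\kappa'I_P)$. By Strassen's theorem and the gluing lemma, $X$ can be coupled with the pair $(Y,\xi)$ so that $\Delta^P-\Delta^Q-\xi\to0$ in probability. Under this coupling,
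\[
\sup_h\Bigl|e^{\Lambda^P_h(X)}-e^{\Lambda^Q_h(Y)}\,e^{h^\top\xi-h^\top\Sigma h/2}\Bigr|\to0
\]
in probability. By \eqref{eq:expmom} this supremum is bounded in $L^2$, so it also tends to zero in $L^1$.

Define $k_h$ by integrating against a regular conditional distribution of $X$ given $Y$. Since $\sup_h|e^{\Lambda^P_h}|$ is integrable, $k_h$ is almost surely holomorphic. Finally, $\E[e^{h^\top\xi-h^\top\Sigma h/2}\mid Y]=1$ for every complex $h$. Conditioning on $Y$ therefore gives \eqref{eq:close}.
\end{proof}

\subsection{Completion of the proof}

Write $\theta=\theta_0+h/\sqrt n$, and let $\eta\in(0,1)$ be a constant to be chosen.

\medskip\noindent\textbf{Step 1} (An approximate conversion, with discards)

Let $E$ be the set of $y$ for which $k_h(y)$ is holomorphic in $h$ and
\[
\sup_h\bigl|k_h(y)e^{-\Lambda^Q_h(y)}-1\bigr|\le\eta/2.
\]
By \eqref{eq:expmom} and \eqref{eq:close}, $Q_{\theta_0,n}(E^c)\to0$ as $n\to\infty$ with $\eta$ fixed.

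Read $n'$ observations $X$. Draw $Y$ from its conditional distribution given $X$ under the coupling of Lemma~\ref{lem:coupling}. If $Y\in E$, output it with probability $1-\eta$. In all other cases discard it.

When the true parameter is $\theta$, the pair $(X,Y)$ has density $e^{\Lambda^P_h(X)}$ with respect to the coupling. So $Y$ has density $k_h$ with respect to $Q_{\theta_0,n}$. The output of this step therefore has the sub-probability law
\[
S_\theta=(1-\eta)\,\one_E\,k_h\,Q_{\theta_0,n}.
\]

\medskip\noindent\textbf{Step 2} (The remainder)

The difference $Q_{\theta,n}-S_\theta$ has density $e^{\Lambda^Q_h}r_h$ with respect to $Q_{\theta_0,n}$, where
\[
r_h=1\ \text{ on }E^c,\qquad r_h=\eta-(1-\eta)\bigl(k_he^{-\Lambda^Q_h}-1\bigr)\ \text{ on }E.
\]
Since $k_0=1$, we have $r_0=\eta\one_E+\one_{E^c}$. By the definition of $E$, $|r_h/r_0-1|\le1/2$ for all $h\in\D(0,1)$. Consequently,
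\[
Q_{\theta,n}-S_\theta=e^{L_\theta}\nu,\qquad\text{where }\nu=r_0\,Q_{\theta_0,n}\ \text{ and }\ L_\theta=\Lambda^Q_h+\log(r_h/r_0).
\]
The function $L_\theta$ is holomorphic on $\D(\theta_0,n^{-1/2})$, is real for real $\theta$, and vanishes at $\theta_0$. It is bounded by $\bar L=1+\sup_h|\Lambda^Q_h|$. By \eqref{eq:expmom}, Lemma~\ref{lem:rejection} applies when $n$ is large.

After a discard, run the sampler of Lemma~\ref{lem:rejection} on unread observations. The probability of a discard is exactly the total mass of $e^{L_\theta}\nu$. Hence, for $\theta$ near $\theta_0$, the final output has law
\[
S_\theta+e^{L_\theta}\nu=Q_{\theta,n}.
\]

\medskip\noindent\textbf{Step 3} (The cost)

The procedure is light-tailed, because Step 1 reads $n'$ observations and the sampler is light-tailed. Under $\theta_0$ the probability of a discard is the total mass of $\nu$, which cancels the denominator in Lemma~\ref{lem:rejection}. So the cost is at most
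\[
n'+C_0n\int e^{2\bar L}d\nu\le n\Bigl\{\kappa'+C_0\,\eta\,\E e^{2\bar L}+C_0\bigl(\E e^{4\bar L}\bigr)^{1/2}Q_{\theta_0,n}(E^c)^{1/2}\Bigr\},
\]
where the expectations are under $Q_{\theta_0,n}$. By \eqref{eq:expmom} they are bounded for large $n$, and they do not depend on $\eta$. Choose first $\eta$ small and then $n$ large, so that the expression in braces is less than $\kappa$. \qed

\section{Proof of Theorem~\ref{thm:finite}}\label{app:finite}

Let $\sigma$ be the image of $G-G'$ under $\psi$. It is a signed measure with at most $2k$ atoms in the compact set $\psi(\Theta)$. Put
\[
\|\sigma\|_*=\sup\Bigl\{\Bigl|\int\phi\,d\sigma\Bigr|:\ \|\phi\|_{C^{2k}(\R^D)}\le1\Bigr\}.
\]

\medskip\noindent\textbf{Step 1} (The Gaussian distance controls $\|\sigma\|_*$)

We claim that
\begin{equation}\label{eq:star}
\|\sigma\|_*\le C\,V(\Gamma_{G,t},\Gamma_{G',t})\qquad\text{for all }t\ge1.
\end{equation}
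Adding noise does not increase $V$, so it suffices to treat $t=1$.

Let $x_0,\dots,x_p$ be the atoms of $\sigma$, where $p<2k$. By the formula for Kergin interpolation \cite{MM}, a function $\phi\in C^{2k}$ agrees at these points with the polynomial
\[
x\mapsto\sum_{j=0}^p\int_{\mathbb S_j}D^j\phi\Bigl(x_0+\sum_{i=1}^jt_i(x_i-x_0)\Bigr)[x-x_0,\dots,x-x_{j-1}]\,dt,
\]
where $\mathbb S_j=\{t\in[0,1]^j:\sum_it_i\le1\}$. The coefficients of this polynomial are bounded by $C\|\phi\|_{C^{2k}}$. Therefore
\[
\|\sigma\|_*\le C\max_{\|\alpha\|<2k}\Bigl|\int x^\alpha d\sigma\Bigr|.
\]

Let $f$ be the convolution of $\sigma$ with the standard normal density. Then $\|f\|_1=2V(\Gamma_{G,1},\Gamma_{G',1})$, and $\int x^\alpha d\sigma=\int H_\alpha f$ for the Hermite polynomial $H_\alpha$. Testing $\sigma$ against a translate of the normal density, multiplied by a fixed cutoff function, gives $|f(y)|\le C\|\sigma\|_*e^{-|y|^2/4}$. By the Cauchy--Schwarz inequality,
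\[
\|\sigma\|_*\le C\max_{\|\alpha\|<2k}\Bigl(\int|f|\Bigr)^{1/2}\Bigl(\int H_\alpha^2|f|\Bigr)^{1/2}\le C\|f\|_1^{1/2}\|\sigma\|_*^{1/2}.
\]
This proves \eqref{eq:star}.

\medskip\noindent\textbf{Step 2} (The conversion error has small derivatives)

The inequalities \eqref{eq:ab} persist on a compact neighborhood $\Theta'$ of $\Theta$. So does the injectivity of $P$ and $\psi$, because a map that is an injective immersion along a compact set is injective near that set. Take $K_N$ from Theorem~\ref{thm:mix} applied to $\Theta'$.

Let $\zeta$ be a smooth function supported in $\Theta'$ and equal to one on $\Theta$. For an event $E$, define
\[
\phi(\theta)=\zeta(\theta)\bigl\{K_NP_{\theta,N}(E)-\Gamma_{\delta_\theta,aN}(E)\bigr\}.
\]
Then $\|\phi\|_\infty\le Ce^{-cN}$. Both terms in braces are images under Markov kernels of $N$-fold products of kernels that are smooth in the variation norm. So Leibniz's rule gives $\|\phi\|_{C^{4k}}\le CN^{4k}$. By the Landau--Kolmogorov inequality,
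\[
\|\phi\|_{C^{2k}}\le C\|\phi\|_\infty^{1/2}\|\phi\|_{C^{4k}}^{1/2}\le Ce^{-cN},
\]
with a smaller $c$ and uniformly in $E$.

Since $\psi$ is an embedding near $\Theta$, there is a smooth compactly supported map $\chi:\R^D\to\R^q$ with $\chi(\psi(\theta))=\theta$ on $\Theta$. Hence
\[
\Bigl|\int\phi\,d(G-G')\Bigr|=\Bigl|\int\phi\circ\chi\,d\sigma\Bigr|\le Ce^{-cN}\|\sigma\|_*.
\]

\medskip\noindent\textbf{Step 3} (Conclusion)

Taking the supremum over $E$, we obtain
\[
V(\Gamma_{G,aN},\Gamma_{G',aN})\le V(K_NP_{G,N},K_NP_{G',N})+Ce^{-cN}\|\sigma\|_*.
\]
The first term on the right is at most $V(P_{G,N},P_{G',N})$. For $N\ge1/a$, the lower bound now follows from \eqref{eq:star} with $t=aN$.

The same argument applied to $K_N'$ gives
\[
V(P_{G,N},P_{G',N})\le V(\Gamma_{G,bN},\Gamma_{G',bN})+Ce^{-cN}\|\sigma\|_*,
\]
and the upper bound follows from \eqref{eq:star} with $t=bN$. \qed

\section{Proof of Theorem~\ref{thm:smooth}}\label{app:smooth}

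Take $\psi(\theta)=\theta$. Estimators may be restricted to $[0,L]$, so the loss is bounded. It is also convex, so randomization does not affect the risk. If $C_*$ is large, the error in Corollary~\ref{cor:transfer} is at most $C/m$, which is negligible. It remains to prove the upper bound for noise variance $1/(aN)$ and the lower bound for noise variance $1/(bN)$.

Put $x=mN^{-s-q/2}$. The claimed rate is of order $m^{-s/(2s+q)}$ if $x\le1$, and of order $\{N\log(e+x)\}^{-s/2}$ if $x>1$.

\medskip\noindent\textbf{Step 1} (Upper bound)

Let $\varphi$ be smooth, even, equal to one near zero and supported in the Euclidean unit ball. Use the deconvolution kernel whose Fourier transform is $\varphi(\xi/\omega)\exp\{\|\xi\|_2^2/(2aN)\}$. The resulting kernel estimator has bias at most $C\omega^{-s}$. The density of the observations is bounded by $L$, so by Plancherel's theorem its variance is at most
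\[
Cm^{-1}\omega^qe^{\omega^2/(aN)}.
\]
If $x\le1$, take $\omega=m^{1/(2s+q)}\le\sqrt N$. If $x>1$, take $\omega^2=\frac a2N\log(e+x)$. In the second case the variance is at most
\[
CN^{-s}x^{-1}(e+x)^{1/2}\{\log(e+x)\}^{q/2}\le C\{N\log(e+x)\}^{-s}.
\]
Both choices give the claimed rate.

\medskip\noindent\textbf{Step 2} (Lower bound)

The lower bound $cm^{-s/(2s+q)}$ holds even when the latent parameters are observed \cite{Tsybakov}. So suppose that $x>1$. Let $J$ be the smallest even integer that is at least $\log(e+x)$, and put $\omega=C_1\sqrt{JN}$. Fix a ball $U\subset\Theta$ about $\theta_*$ on which $g_0$ is bounded below. Let $\chi$ be smooth and supported in $(-1/2,1/2)^q$, with $\chi(0)=1$. Define
\[
\Delta(\theta)=\epsilon\,\omega^{-s}\binom J{J/2}^{-1}\sum_{j=0}^J(-1)^j\binom Jj\,\chi\bigl(\omega(\theta-\theta_*)-(j-J/2)e_1\bigr).
\]
The bumps are disjoint, so $\Delta$ has H\"older norm at most $C\epsilon$. Also $\int\Delta=0$ and $|\Delta(\theta_*)|=\epsilon\omega^{-s}$.

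The support of $\Delta$ is within distance $J/\omega$ of $\theta_*$. Since $J\le3\log m\le3N$, a large constant $C_1$ places it in the ball concentric with $U$ of half the radius. Thus $g_0+\Delta\in\mathcal G$ for small $\epsilon$. We also take $C_1\ge\max\{1,e\sqrt b\}$.

Let $f$ be the density of $\Nc(0,(bN)^{-1}\Id)$. Orthogonality of the Hermite polynomials gives $\|\partial_1^Jf\|_2\le CN^{q/4}(bN)^{J/2}\sqrt{J!}$. The sum defining $\Delta$ is a $J$-th difference with step $1/\omega$. By Young's inequality,
\[
\|\Delta*f\|_2\le C\epsilon\,\omega^{-s-q}\,\omega^{-J}\|\partial_1^Jf\|_2\le C\epsilon\,e^{-J}N^{-s/2-q/4}.
\]

On $U$ the density $g_0*f$ is bounded below. Outside $U$, the integral of $|\Delta*f|$ is at most $Ce^{-cN}$. So $m$ times the squared Hellinger distance between $g_0*f$ and $(g_0+\Delta)*f$ is at most
\[
Cm\|\Delta*f\|_2^2+Cme^{-cN}\le C\epsilon^2xe^{-2J}+Cme^{-cN}.
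\]
This is small when $\epsilon$ is small and $C_*$ is large. Le Cam's two-point method gives a lower bound of order $\omega^{-s}$, as required. \qed

\section{Proof of Proposition~\ref{prop:sharp}}\label{app:sharp}

For $0<\gamma<1$, let $H_\gamma(P_0,P_1)=\int p_0^\gamma p_1^{1-\gamma}$ be the Hellinger transform. It is multiplicative over products, and Markov kernels do not decrease it. Suppose that $V(KP_i,Q_i)\le\delta$ for $i=0,1$. Then H\"older's inequality gives
\begin{equation}\label{eq:hell}
H_\gamma(Q_0,Q_1)\ge H_\gamma(P_0,P_1)-(2\delta)^\gamma-(2\delta)^{1-\gamma}.
\end{equation}

a) Take $\gamma=1/2$ and the parameters $\theta_0$ and $\theta_0+h/\sqrt N$. The transforms of the two product models converge to $\exp(-h^\top I_Ph/8)$ and $\exp(-Rh^\top I_Qh/8)$. The second limit is smaller than the first, so \eqref{eq:hell} bounds the deficiency away from zero.

b) Take $\gamma=1/3$ and the parameters $2$ and $2e^x$. For one observation, $-\log H_{1/3}$ equals
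\[
\tfrac13+\tfrac23e^{2x}-e^{4x/3}=\tfrac49x^2+\tfrac{40}{81}x^3+O(x^4)
\]
in the Poisson model, and
\[
\tfrac49(e^x-1)^2=\tfrac49x^2+\tfrac{36}{81}x^3+O(x^4)
\]
in the Gaussian model. With $x=\pm N^{-1/2}$, the transforms of the $N$-fold products differ by at least $cN^{-1/2}$. The sign of the difference changes with the sign of $x$. So \eqref{eq:hell} gives $\delta^{1/3}\ge cN^{-1/2}$ for both directions of conversion.

c) Let $\theta_j=1/4+j/(2N+2)$ for $0\le j\le N+1$. Let $G$ put mass $2^{-N}\binom{N+1}j$ on $\theta_j$ for even $j$, and let $G'$ do the same for odd $j$. A difference of order $N+1$ annihilates polynomials of degree at most $N$, so $P_{G,N}=P_{G',N}$.

Put $\omega=2\pi(N+1)$. The function $y\mapsto\cos\{\omega(y-1/4)\}$ has mean $e^{-\omega^2/(2aN)}$ under $\Gamma_{G,aN}$, and the opposite mean under $\Gamma_{G',aN}$. The claim follows because $\omega^2/(2aN)\le8\pi^2N/a$.

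d) Under any conversion, the probability that the first output coordinate lies in $E$ is a polynomial in $\theta$ of degree at most $N$. So $Q_\theta(E)$ is uniformly within $Ce^{-cN}$ of such a polynomial for all large $N$. By Bernstein's theorem on polynomial approximation, it is real analytic on $\Theta$. \qed

\end{document}
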